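\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbh}{\mathbb{H}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial_\infty}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\inj}{inj}

\title{A sharp entropy Schwarz lemma and\\ the minimal length of nonsimple closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed orientable Riemannian surface of genus at least two and volume entropy $h$ admits a $2h$-Lipschitz homotopy equivalence to a hyperbolic surface. No curvature bound is assumed, and the constant $2$ is optimal in every genus. We deduce that the infimum of entropy times length, over all orientable Riemannian surfaces and all primitive homotopy classes with at least $k$ self-intersections, is $\log(4k)+1+o(1)$. The comparison of lengths extends to geodesic currents and to Hitchin representations of every rank.
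\end{abstract}

\section{Introduction}

On a hyperbolic surface, a closed geodesic that crosses itself cannot be short. This goes back to Hempel \cite{He} and Yamada \cite{Ya}. Let $M_k$ be the least length of a primitive closed geodesic with at least $k$ self-intersections, taken over all complete orientable hyperbolic surfaces of finite area. Basmajian \cite{Bas} proved that $\frac12\log\frac k2\leqslant M_k\leqslant 2\cosh^{-1}(2k+1)$. Shen and Wang \cite{SW} found the growth rate
\begin{equation}\label{eqn:SW}
M_k=(2+o(1))\log k .
\end{equation}
Basmajian, Parlier and Vo \cite{BPV} then showed that $M_k=2\cosh^{-1}(2k+1)$ for all large $k$, and Shen \cite{Sh} lowered the threshold on $k$.

It is natural to ask how much of this depends on curvature. If a closed surface $(\Sigma,g)$ of genus at least two has curvature at least $-a^2$, the Ahlfors--Schwarz lemma \cite{Ah} shows that the identity map to the conformal hyperbolic metric is $a$-Lipschitz. Every universal lower bound for hyperbolic lengths then passes to $g$. But a curvature bound is destroyed by small $C^0$ perturbations, and it has no meaning for many length functions on a surface group. The usual replacement is the \emph{entropy}
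$$h(g)=\limsup_{R\to\infty}\frac1R\log\#\{\alpha\in\pi_1(\Sigma)\,:\,d(p,\alpha p)\leqslant R\},$$
where $p$ is a point of the universal cover. On a closed surface this is the volume entropy, and the curvature bound above implies $h(g)\leqslant a$.

Several inequalities of hyperbolic geometry have been given entropy versions. Examples are Katok's area inequality \cite{Ka}, the Margulis lemmas of Besson, Courtois, Gallot and Sambusetti \cite{BCGS}, and the $\log(2k-1)$ theorem and collar lemma of Balacheff and Merlin \cite{BM}. Our main result is an entropy version of the Schwarz lemma itself.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed orientable surface of genus at least two, and let $g$ be any Riemannian metric on $\Sigma$. There are a hyperbolic metric $g_0$ on $\Sigma$ and a map $(\Sigma,g)\to(\Sigma,g_0)$ which is homotopic to the identity and $2h(g)$-Lipschitz. In particular, the minimal lengths in every free homotopy class $\gamma$ satisfy
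\begin{equation}\label{eqn:main}
\ell_{g_0}(\gamma)\leqslant 2h(g)\,\ell_g(\gamma).
\end{equation}
For every $\Sigma$ the constant $2$ is optimal, even for \eqref{eqn:main}.
\end{thm}

Thus all universal lower bounds for hyperbolic lengths hold without curvature assumptions, at the cost of a factor $2$. For instance, let $m(\gamma)$ be the infimum of the length of $\gamma$ over Teichm\"uller space, studied in \cite{BMo,BMP}. Then for every closed curve
$$\tfrac12m(\gamma)\leqslant\inf_g h(g)\,\ell_g(\gamma)\leqslant m(\gamma).$$
The bound of Gao, Wang and Wang \cite{GWW} for filling geodesics transfers in the same way. Theorem \ref{thm:main} should be compared with the natural map of Besson, Courtois and Gallot \cite{BCG}. There the target is prescribed and the entropy bounds the Jacobian. Here the target has to be found, and the entropy bounds the Lipschitz constant.

We use Theorem \ref{thm:main} to solve the curvature-free version of the problem of $M_k$ up to an error $o(1)$. The \emph{self-intersection number} of a free homotopy class is the least number of double points of a generic representative. Let $E_k$ be the infimum of $h(g)\ell(\gamma)$ over all connected orientable Riemannian surfaces, not necessarily compact or complete, and all closed curves $\gamma$ whose class is primitive and has self-intersection number at least $k$.

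\begin{thm}\label{thm:Ek}
For every $k\geqslant1$ we have $\frac12M_k\leqslant E_k<\log(4k+1)+1$. Moreover,
$$\lim_{k\to\infty}\bigl(E_k-\log(4k)\bigr)=1 .$$
\end{thm}

So the growth rate \eqref{eqn:SW} is exactly halved when curvature is replaced by entropy. We do not determine $E_k$ exactly for a fixed $k$.

Inequality \eqref{eqn:main} also holds for length functions that do not come from Riemannian metrics. A geodesic current $\mu$ on $\Sigma$ (see \cite{Bon}) is \emph{filling} if its intersection number $i(\mu,\cdot)$ with every nonzero current is positive. Its entropy $h(\mu)$ is the exponential growth rate of the number of free homotopy classes $\gamma$ with $i(\mu,\gamma)\leqslant R$.

\begin{thm}\label{thm:currents}
For every filling geodesic current $\mu$ on a closed orientable surface of genus at least two, there is a hyperbolic metric $g_0$ such that $\ell_{g_0}(\gamma)\leqslant2h(\mu)\,i(\mu,\gamma)$ for all $\gamma$.
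\end{thm}

A different comparison between currents and hyperbolic metrics, with constants depending on the topology, is due to Sapir \cite{Sa}. Theorem \ref{thm:currents} applies to the positively ratioed representations of Martone and Zhang \cite{MZ}, and gives the following.

\begin{cor}\label{cor:hitchin}
Let $\rho:\pi_1(\Sigma)\to\PSL_n(\bbr)$ be a Hitchin representation of a closed surface group. Let $\lambda_1$ and $\lambda_n$ denote the largest and smallest moduli of eigenvalues. There is a hyperbolic metric $g_0$ on $\Sigma$ such that
$$\log\frac{\lambda_1(\rho(\gamma))}{\lambda_n(\rho(\gamma))}\geqslant\frac{n-1}2\,\ell_{g_0}(\gamma)\qquad\text{for all }\gamma .$$
\end{cor}

Lee and Zhang \cite{LZ} asked whether this holds with $n-1$ in place of $\frac{n-1}2$. Tholozan \cite{Tho} proved it for $n=3$ and explained why it fails for $n\geqslant4$. By Corollary \ref{cor:hitchin}, it fails by at most a factor $2$, whatever the rank and the genus.

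The proof of Theorem \ref{thm:main} has three parts. In \S\ref{sec:conn} we show that a discrete $\PSL_2(\bbr)$-connection of negative degree and nonnegative curvature can be made flat without increasing its largest edge length. In \S\ref{sec:ps} we build such a connection, with edges of length $2h$, from the Patterson--Sullivan measures of a square complex. In \S\ref{sec:estimate} we reduce general metrics to square complexes by a theorem of Schrijver, and prove the results above.

Some of the ideas have known sources. Minimizing a Lipschitz constant and examining the maximally stretched set comes from Thurston \cite{Th} and Gu\'eritaud and Kassel \cite{GK}. The multipliers in \S\ref{sec:conn} are a Lorentzian form of the Maxwell--Cremona lift of a stressed graph. The monotonicity of holonomy in Lemma \ref{lemma:stokes} is standard for confoliations \cite{ET}. Parametrizing the fibres of a flat circle bundle by measures to obtain a connection by rotations is also due to Thurston, who used harmonic measures; see \cite{AMN}. Lemma \ref{lemma:spiral} adapts the single-excursion argument of \cite{SW}.

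\section{Connections of nonnegative curvature}\label{sec:conn}

Unless stated otherwise, $\Sigma$ is a closed oriented surface with Euler characteristic $\chi<0$, and $\Gamma=\pi_1(\Sigma)$. A tilde denotes the preimage in the universal cover $\wt\Sigma$. A representation $\Gamma\to\PSL_2(\bbr)$ is \emph{Fuchsian} if it is discrete and faithful. It then defines a hyperbolic metric on $\Sigma$. By Goldman's theorem \cite{Go}, a representation is Fuchsian if and only if its Euler number is $\pm\chi$. In particular, a limit of Fuchsian representations is Fuchsian.

\subsection{Discrete connections}

We use the disk model of $\bbh^2$, with center $o$ and boundary $\bbr/2\pi\bbz$. Let $R_c(\theta)=\theta+c$ be the \emph{rotation} by $c\in\bbr$, and put $Z=R_{2\pi}$. Let $\mathbf H$ be the group of increasing homeomorphisms of $\bbr$ commuting with $Z$. Let $\mathbf G\subset\mathbf H$ consist of the lifts of elements of $\PSL_2(\bbr)$. For $A\in\mathbf G$ put $|A|=d(o,Ao)$.

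The Lie algebra $\mathfrak g$ of $\mathbf G$ consists of the vector fields $U(\theta)\partial_\theta$ with $U\in\operatorname{span}(1,\cos\theta,\sin\theta)$, and $\Ad$ acts by push-forward. The fields with $U\geqslant0$ form an $\Ad$-invariant cone $\mathcal C$, which contains $\partial_\theta$ in its interior.

Let $Q$ be a finite cell decomposition of $\Sigma$. A \emph{connection} $A$ consists of an element $A_e\in\mathbf H$ for each oriented edge, with $A_{\bar e}=A_e^{-1}$ for the reversed edge, and an integer $n_f$ for each face. If $e_1,\dots,e_r$ is the counterclockwise boundary of $f$, the \emph{holonomy} of $f$ is
$$H_f=Z^{n_f}A_{e_r}\cdots A_{e_1}.$$
Changing the first edge conjugates $H_f$. The \emph{degree} of $A$ is $\sum_fn_f$. We call $A$
\begin{itemize}
\item \emph{flat} if $H_f$ is the identity for all $f$;
\item \emph{nonnegative} if $H_f(\theta)\geqslant\theta$ for all $f$ and $\theta$;
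\item \emph{M\"obius} if all $A_e$ lie in $\mathbf G$, in which case we put $\|A\|=\max_e|A_e|$.
\end{itemize}
Every oriented edge occurs exactly once in the counterclockwise boundaries of the faces. Hence
\begin{equation}\label{eqn:rot}
\sum_fH_f(0)=2\pi\deg A\qquad\text{if all $A_e$ are rotations.}
\end{equation}

Suppose that $A$ is flat, and fix a vertex $x_0$ of $\wt Q$. Composing the $A_e$ along an edge path from $x_0$ to a vertex $x$ gives a homeomorphism $P_x$ of $\bbr/2\pi\bbz$ that does not depend on the path. We have $P_{\alpha x}=P_xP_{\alpha x_0}$ for $\alpha\in\Gamma$, so $\rho(\alpha)=P_{\alpha x_0}^{-1}$ is a representation, the \emph{monodromy} of $A$. The cochain $(n_f)$ represents its Euler class up to sign, so its Euler number is $\pm\deg A$ (see \cite{Gh}).

\begin{lemma}\label{lemma:develop}
If $A$ is a flat M\"obius connection of degree $\chi$, its monodromy $\rho$ is Fuchsian. There is a $\rho$-equivariant map $F$ from the vertices of $\wt Q$ to $\bbh^2$ with $d(F(x),F(y))\leqslant\|A\|$ whenever $x$ and $y$ are adjacent.
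\end{lemma}

\begin{proof}
Apply Goldman's theorem, and take $F(x)=P_x^{-1}o$.
\end{proof}

\subsection{Flattening a connection}

\begin{thm}\label{thm:flatten}
For every nonnegative M\"obius connection $A^0$ of negative degree, there is a flat M\"obius connection $A$ of the same degree with $\|A\|\leqslant\|A^0\|$.
\end{thm}

\begin{proof}
We minimize $\|A\|$ among nonnegative M\"obius connections of the given degree, and show that a minimizer is flat.

\smallskip\noindent\emph{Step 1: a minimizer exists.}
We can multiply $A_e$ by $Z$ and adjust the integers of the adjacent faces so that the holonomies, the degree and $\|A\|$ do not change. So we may assume that $A_e(0)\in[0,2\pi]$ for one orientation of each edge. With the bound $\|A\|\leqslant\|A^0\|$, this confines the $A_e$ to a compact set. Nonnegativity then bounds each $n_f$ from below, and the sum of the $n_f$ is fixed. Hence a minimizer $A$ exists. If $\|A\|=0$, all $A_e$ are rotations and \eqref{eqn:rot} gives $\deg A\geqslant0$. Therefore $\|A\|>0$.

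\smallskip\noindent\emph{Step 2: multipliers.}
Consider variations $A_e^\eps=A_e\exp(\eps U_e)$, where $U_e\in\mathfrak g$ and $U_{\bar e}=-\Ad(A_e)U_e$. For a face $f$ with boundary $e_1,\dots,e_r$, put $S_j=A_{e_j}\cdots A_{e_1}$ and $S_0=\mathrm{id}$. Then
$$H_f^\eps=H_f\exp\bigl(\eps D_fU+O(\eps^2)\bigr),\qquad D_fU=\sum_{j=1}^r\Ad(S_{j-1})^{-1}U_{e_j}.$$
Let $\Fix_f\subset\bbr/2\pi\bbz$ be the image of the set of fixed points of $H_f$ in $\bbr$. Call an edge \emph{long} if $|A_e|=\|A\|$. For a long edge, define $\lambda_e\in\mathfrak g^*$ by
\begin{equation}\label{eqn:lambda}
\lambda_e(V)=\frac{d}{d\eps}\Big|_{\eps=0}|A_e\exp(\eps V)|=\frac{d}{d\eps}\Big|_{\eps=0}d\bigl(o,\exp(-\eps V)A_e^{-1}o\bigr).
\end{equation}

Consider the following compact family of linear functionals of $U$:
$$(D_fU)(\theta)\quad(f\text{ a face},\ \theta\in\Fix_f),\qquad\qquad-\lambda_e(U_e)\quad(e\text{ long}).$$
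Suppose that they are all positive at some $U$, and take $\eps>0$ small. Near $\Fix_f$ we have $H^\eps_f(\theta)\geqslant H_f(\theta)\geqslant\theta$. Away from $\Fix_f$ we have $H_f^\eps(\theta)>\theta$ by continuity. So $A^\eps$ is nonnegative and $\|A^\eps\|<\|A\|$, which is impossible.

By the separation theorem, $0$ lies in the convex hull of the family. Thus there are numbers $w_e=w_{\bar e}\geqslant0$, vanishing unless $e$ is long, and functionals $v_f\in\mathfrak g^*$, each a nonnegative combination of evaluations at points of $\Fix_f$, such that
$$\sum_fv_f(D_fU)=\sum_{\{e,\bar e\}}w_e\lambda_e(U_e)\qquad\text{for all }U.$$
The $w_e$ and $v_f$ are not all zero. For the edge $e=e_j$ in the boundary of $f$, put $v_e=v_f\circ\Ad(S_{j-1})^{-1}$. Every $v_e$ is nonnegative on $\mathcal C$. Varying one edge at a time gives
\begin{equation}\label{eqn:balance}
v_e-v_{\bar e}\circ\Ad(A_e)=w_e\lambda_e\qquad\text{for every oriented edge }e,
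\end{equation}
where the right side is zero if $e$ is not long.

\smallskip\noindent\emph{Step 3: no $v_f$ vanishes.}
For a long edge, $\lambda_e$ is nonzero and vanishes at $\partial_\theta$, so it takes both signs on $\mathcal C$. If $v_e=0$, then \eqref{eqn:balance} shows that $w_e\lambda_e\leqslant0$ on $\mathcal C$. This forces $w_e=0$ and $v_{\bar e}=0$. Since $\Sigma$ is connected, the vanishing of one $v_f$ would make all the multipliers vanish.

\smallskip\noindent\emph{Step 4: all holonomies are trivial.}
Call a functional \emph{null} if it is a positive multiple of the evaluation at a single point, and call $f$ null if $v_f$ is. If $f$ is not null, $\Fix_f$ has at least two points. Since $H_f\geqslant\mathrm{id}$, the derivative of $H_f$ is $1$ at both, and so $H_f=\mathrm{id}$.

For a null functional $v$, choose an upper half-plane coordinate $z$ on $\bbh^2$ with the evaluation point at $\infty$, scaled so that
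$$v\bigl((c_0+c_1z+c_2z^2)\partial_z\bigr)=c_2 .$$
This determines the function $X_v=\operatorname{Re}z$ up to an additive constant. For $S\in\mathbf G$, the functional $v\circ\Ad(S)^{-1}$ is null and its function is $X_v\circ S^{-1}$. For an edge $e$ in the boundary of a null face, put
$$\Delta_e=X_{v_e}(A_e^{-1}o)-X_{v_e}(o).$$

Let $f$ be null. The evaluation point of $v_f$ lies in $\Fix_f$, and $H_f\geqslant\mathrm{id}$. So in the coordinate of $v_f$, the holonomy acts by $z\mapsto z+b_f$ with $b_f\geqslant0$. Since $\Delta_{e_j}=X_{v_f}(S_j^{-1}o)-X_{v_f}(S_{j-1}^{-1}o)$, we get
\begin{equation}\label{eqn:telescope}
\sum_{j=1}^r\Delta_{e_j}=X_{v_f}(H_f^{-1}o)-X_{v_f}(o)=-b_f .
\end{equation}
There are two cases for an edge $e$ of a null face.
\begin{enumerate}
\item If $w_e=0$, then $v_{\bar e}=v_e\circ\Ad(A_e)^{-1}$ by \eqref{eqn:balance}. So $\bar e$ also belongs to a null face, and $\Delta_{\bar e}=-\Delta_e$.
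\item If $w_e>0$, let $T=\partial_z$ in the coordinate of $v_e$. Then $T\in\mathcal C$ and $v_e(T)=0$, so \eqref{eqn:balance} gives $\lambda_e(T)\leqslant0$. By \eqref{eqn:lambda}, $\lambda_e(T)$ is the derivative of the distance from $o$ to $A_e^{-1}o$ as the second point moves horizontally to the left. It has the sign of $-\Delta_e$. Hence $\Delta_e\geqslant0$.
\end{enumerate}
Summing \eqref{eqn:telescope} over all null faces gives $\sum_fb_f\leqslant0$. Thus every $b_f$ is zero. So $H_f$ acts trivially on the circle and has a fixed point in $\bbr$, and it is the identity.
\end{proof}

\section{Connections from Patterson--Sullivan measures}\label{sec:ps}

\subsection{Taut curve systems}

Let $\bd$ be the circle at infinity of $\wt\Sigma$, oriented as its boundary. A finite graph $G\subset\Sigma$ is \emph{cellular} if its complementary regions are disks. If its edges have positive lengths, $h(G)$ denotes the exponential growth rate of balls in the path metric of $\wt G\subset\wt\Sigma$.

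A \emph{curve system} is a finite family of immersed closed curves with only transverse double points. We call it \emph{taut} if it is cellular, its curves are primitive, and their lifts to $\wt\Sigma$ are embedded \emph{lines}, any two of which meet at most once. Each line has two endpoints in $\bd$. Two lines with a common endpoint are invariant under a common nontrivial element of $\Gamma$, so they cannot meet exactly once. Hence crossing lines have four distinct endpoints, and these alternate.

In this section $C$ is a taut system and $Q$ is the dual cell decomposition. Its faces are squares, one for each double point. We give the edges length $1$, write $d$ for the graph metric on the vertex set $\mathcal V$ of $\wt Q$, and put
$$h=h(Q)>0,\qquad L=2h .$$

\begin{lemma}\label{lemma:walls}
The distance $d(x,y)$ is the number of lines separating $x$ from $y$.
\end{lemma}

\begin{proof}
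It suffices to show that a shortest path does not cross a line $\lambda$ twice. If it did, each line crossing $\lambda$ between two consecutive crossing points would separate these points, and so would cross the path between them. Running alongside $\lambda$ instead would shorten the path by at least $2$.
\end{proof}

For an oriented edge $e$ of $\wt Q$ from $x$ to $y$, the line dual to $e$ divides $\bd$ into two open arcs. Let $I_e$ be the one on the side of $y$.

\begin{lemma}\label{lemma:PS}
There is a $\Gamma$-equivariant family $(\nu_x)_{x\in\mathcal V}$ of probability measures on $\bd$, with full support and without atoms, such that $\nu_y$ is proportional to $\exp(L\mathbf 1_{I_e})\,\nu_x$ for every edge $e$ from $x$ to $y$.
\end{lemma}

\begin{proof}
This is Patterson's construction \cite{Pa,Co}. The numbers $a_n=\max_x\#\{p:d(x,p)=n\}$ are submultiplicative, so $a_n\geqslant e^{hn}$. As there are finitely many orbits of vertices, $P(s)=\sum_{p\in\mathcal V}e^{-sd(x_0,p)}$ tends to infinity when $s\downarrow h$. Along a sequence $s\downarrow h$, the measures $P(s)^{-1}\sum_pe^{-sd(x,p)}\delta_p$ on $\mathcal V\cup\bd$ converge for all $x$. The limits $\hat\nu_x$ are nonzero, mutually equivalent measures on $\bd$. They form an equivariant family, so their masses are bounded. Their common support is invariant and therefore equals $\bd$.

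Let $x_0,x_1,\dots$ be a geodesic ray ending at $\xi$. By Gromov hyperbolicity there is a constant $c$ such that, for each $n$, we have $d(x_n,p)\leqslant d(x_0,p)-n+c$ for all $p$ near $\xi$. So $\hat\nu_{x_n}(\{\xi\})\geqslant e^{h(n-c)}\hat\nu_{x_0}(\{\xi\})$, and there are no atoms.

By Lemma \ref{lemma:walls}, $d(x,p)-d(y,p)$ is $1$ if $p$ is on the same side as $y$ of the line dual to $e$, and $-1$ otherwise. Thus $\hat\nu_y=e^h\hat\nu_x$ on $I_e$ and $\hat\nu_y=e^{-h}\hat\nu_x$ on $I_{\bar e}$. Now normalize each $\hat\nu_x$.
\end{proof}

\subsection{Three connections}

For $x\in\mathcal V$, choose an orientation-preserving homeomorphism $\theta_x:\bd\to\bbr/2\pi\bbz$ taking $\nu_x$ to the uniform measure. It is unique up to a rotation. Since $\Gamma$ acts freely, we can arrange that $\theta_{\alpha x}\circ\alpha=\theta_x$ for all $\alpha\in\Gamma$.

Let $e$ be an edge from $x$ to $y$. By Lemma \ref{lemma:PS}, the point $\zeta_e$ which bisects $I_e$ for $\nu_x$ also bisects it for $\nu_y$. The points $\zeta_e$ and $\zeta_{\bar e}$ are antipodal in both coordinates. Choose real lifts $m_e^-$ of $\theta_x(\zeta_e)$ and $m_e^+$ of $\theta_y(\zeta_e)$, invariantly under $\Gamma$ and with $m_{\bar e}^+-m_{\bar e}^-=m_e^--m_e^+$.

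Let $\Phi_t\in\mathbf G$ be the flow of $\sin\theta\,\partial_\theta$. It translates by distance $t$ along a diameter, and $R_\pi\Phi_tR_{-\pi}=\Phi_{-t}$. Define
\begin{align*}
B_e&=\text{the lift of $\theta_y\circ\theta_x^{-1}$ taking $m_e^-$ to $m_e^+$},\\
O_e&=R_{m_e^+}\,R_{-m_e^-},\\
A_e&=R_{m_e^+}\,\Phi_L\,R_{-m_e^-}.
\end{align*}
Each of these depends only on the image of $e$ in $Q$, and is inverted when $e$ is reversed. The product of the $B_e$ around a face is a power of $Z$. Choose the integers $n_f$ that make $B$ flat, and use the same integers for $O$ and $A$.

The monodromy of $B$ is $\alpha\mapsto\theta_{x_0}\alpha\theta_{x_0}^{-1}$, which is conjugate to the action of $\Gamma$ on $\bd$. So the common degree of the three connections is $\pm\chi$. The connection $A$ is M\"obius, and $\|A\|=L$.

\subsection{The curvature estimate}

\begin{lemma}\label{lemma:stokes}
Let $W_1,W_2$ be smooth functions of $(t_1,t_2,\theta)\in[0,L]^2\times\bbr$ which are $2\pi$-periodic in $\theta$. Transport $\theta$ in the $t_j$ direction by the equation $d\theta/dt_j=W_j$. If
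$$\Omega:=\partial_1W_2-\partial_2W_1+W_1\partial_\theta W_2-W_2\partial_\theta W_1\geqslant0,$$
then the counterclockwise transport $H$ around the square satisfies $H(\theta)\geqslant\theta$.
\end{lemma}

\begin{proof}
We have $[\partial_1+W_1\partial_\theta,\partial_2+W_2\partial_\theta]=\Omega\,\partial_\theta$. So the hypothesis is preserved by increasing changes of the coordinate $\theta$ that depend on $t$. Using the transport in the $t_2$ direction, we can assume that $W_2=0$. Then $\partial_2W_1\leqslant0$. By comparison of differential equations, the transport along the bottom side is at least the transport along the top side.
\end{proof}

\begin{lemma}\label{lemma:sine}
For $0<q<1$,
$$\frac{\sin\pi q}{\pi q(1-q)}\geqslant1+\frac12\Bigl|q-\sin^2\frac{\pi q}2\Bigr| .$$
\end{lemma}

\begin{proof}
Both sides are invariant under $q\mapsto1-q$, so let $q\leqslant\frac12$. Since $0\leqslant\sin^2\frac{\pi q}2\leqslant2q$, the right side is at most $1+\frac q2$. Since $\sum_{j\geqslant2}j^{-2}<\frac23$ and $q(1+q)\leqslant\frac34$, the left side is
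$$(1+q)\prod_{j\geqslant2}\Bigl(1-\frac{q^2}{j^2}\Bigr)\geqslant(1+q)\Bigl(1-\frac23q^2\Bigr)\geqslant1+\frac q2 .$$
This proves the lemma.
\end{proof}

\begin{prop}\label{prop:curvature}
The connection $A$ is nonnegative and has degree $\chi$.
\end{prop}

\begin{proof}
Identify a square of $\wt Q$ with $[0,L]^2$, preserving orientation. For $j=1,2$, the two sides in the positive $t_j$ direction cross the same line, and so have the same arc $I_j$. The arcs
$$I_1\setminus I_2,\qquad I_1\cap I_2,\qquad I_2\setminus I_1,\qquad\bd\setminus(I_1\cup I_2)$$
have nonempty interiors and occur in this cyclic order. Let $\nu_0$ be the measure at the corner $(0,0)$, and let $\nu_t$ be the probability measure proportional to $\exp(t_1\mathbf 1_{I_1}+t_2\mathbf 1_{I_2})\nu_0$. At the four corners these are the measures of Lemma \ref{lemma:PS}. The masses $(a,b,c,d)$ of the four arcs are proportional to
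$$(a_0e^{t_1},\ b_0e^{t_1+t_2},\ c_0e^{t_2},\ d_0).$$

Rotating the coordinates $\theta_x$ at the corners, or changing the lifts $m_e^\pm$, changes the holonomies of this square only by conjugation by a rotation. So we may measure all angles from the initial point of $I_1$. The midpoints of $I_1$ and $I_2$ are then at
$$m_1=\pi(a+b),\qquad m_2=\pi(2a+b+c).$$
With these lifts each $B_e$ fixes $0$, so $n_f=0$. Along a side in direction $j$, the map $A_e$ is the transport for
$$W_j=\partial_jm_j+\sin(\theta-m_j),$$
and $O_e$ is the transport for $\partial_jm_j$ alone. Put $q=a+c$ and $\delta=m_2-m_1=\pi q$. Substituting in the definition of $\Omega$ gives
\begin{equation}\label{eqn:Omega}
\Omega=\sin\delta+\partial_1\partial_2\delta-(\partial_1\delta)\cos(\theta-m_2)-(\partial_2\delta)\cos(\theta-m_1).
\end{equation}

Let $r=q(1-q)$, $u=\frac{a-c}{a+c}$ and $v=\frac{d-b}{d+b}$, so that $|u|,|v|<1$. From
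$$\frac q{1-q}=\frac{a_0e^{t_1}+c_0e^{t_2}}{b_0e^{t_1+t_2}+d_0},\qquad\partial_2u=-\frac{1-u^2}2,\qquad\partial_2v=-\frac{1-v^2}2,$$
we obtain
\begin{equation}\label{eqn:derivs}
\partial_1q=r\,\frac{v+u}2,\qquad\partial_2q=r\,\frac{v-u}2,\qquad\partial_1\partial_2q=-\frac r2\bigl(1-qu^2-(1-q)v^2\bigr)<0 .
\end{equation}
The holonomy of $O$ is the rotation by the integral of $\partial_1\partial_2\delta$ over the square, which is negative. By \eqref{eqn:rot} the degree is negative, and so it equals $\chi$.

Put $\varphi=\theta-\frac12(m_1+m_2)$ and $s=\sin^2\frac\delta2$. By \eqref{eqn:Omega} and \eqref{eqn:derivs},
$$\frac\Omega{\pi r}=\frac{\sin\pi q}{\pi r}-\frac{1-qu^2-(1-q)v^2}2-\Bigl(v\cos\frac\delta2\cos\varphi+u\sin\frac\delta2\sin\varphi\Bigr).$$
By the inequality $xy\leqslant\frac12(x^2+y^2)$, the last bracket is at most $\frac12\bigl(1+su^2+(1-s)v^2\bigr)$. Hence
$$\frac\Omega{\pi r}\geqslant\frac{\sin\pi q}{\pi r}-1+\frac12(q-s)(u^2-v^2)\geqslant\frac{\sin\pi q}{\pi r}-1-\frac12|q-s|\geqslant0$$
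by Lemma \ref{lemma:sine}. Now apply Lemma \ref{lemma:stokes}.
\end{proof}

Proposition \ref{prop:curvature}, Theorem \ref{thm:flatten} and Lemma \ref{lemma:develop} together give the discrete form of Theorem \ref{thm:main}.

\begin{thm}\label{thm:square}
Let $Q$ be dual to a taut curve system. There are a Fuchsian representation $\rho$ and a $\rho$-equivariant $2h(Q)$-Lipschitz map from the vertices of $\wt Q$ to $\bbh^2$.
\end{thm}

\section{Estimate of lengths}\label{sec:estimate}

\subsection{Multicurves, graphs and metrics}

We use two results from the literature. The first is due to Coornaert and Knieper \cite{CK}. For a proper cocompact isometric action of $\Gamma$ on a proper geodesic space, the exponential growth rate of an orbit equals that of the conjugacy classes counted by translation length. Minimal and stable translation lengths differ by a bounded amount, so either may be used.

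To state the second, let $C$ be a curve system. Let $\crs(C,\gamma)$ be the least number of intersections with $C$ of a curve in the free homotopy class $\gamma$ that avoids the double points. An \emph{opening} of $C$ replaces one double point by two disjoint arcs, in either of the two ways.

\begin{thm}[Schrijver, \cite{Sc1,Sc2}]\label{thm:schrijver}
Let $C$ be a cellular curve system on $\Sigma$ such that every opening changes the function $\crs(C,\cdot)$. Then the curves of $C$ are primitive, and their numbers of self-intersections and mutual intersections are minimal for their homotopy classes.
\end{thm}

For primitive curves, minimality means that the lifts are embedded and meet pairwise at most once \cite{FHS}. So such a system is taut.

Let $\mu$ be a filling weighted multicurve, realized by geodesics of some hyperbolic metric. For each lift $\lambda$, of weight $w_\lambda$, let $s_\lambda$ be the function equal to $\pm\frac12$ on the two sides of $\lambda$ and to $0$ on $\lambda$. Then
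$$d_\mu(p,p')=\sum_\lambda w_\lambda|s_\lambda(p)-s_\lambda(p')|$$
is an invariant pseudometric on $\bbh^2$. It is additive along hyperbolic geodesics, and gives the closed geodesic $\gamma$ the length $i(\mu,\gamma)$.

Suppose that $\mu$ is the multicurve of a taut system with dual complex $Q$. Each line lies at bounded distance from its geodesic. By Lemma \ref{lemma:walls}, $d_\mu$ and the graph metric therefore differ by a bounded amount on each orbit. Hence $i(\mu,\gamma)$ is the stable translation length of $\gamma$ in $\wt Q$, and by \cite{CK}
\begin{equation}\label{eqn:entropies}
h(\mu)=h(Q)=\text{the growth rate of an orbit for }d_\mu .
\end{equation}

\begin{lemma}\label{lemma:taut}
Let $G\subset\Sigma$ be a cellular graph whose edge lengths are positive even integers. There are a taut system with dual complex $Q$, satisfying $h(Q)=h(G)$, and an equivariant $1$-Lipschitz map from the vertices of $\wt G$ to those of $\wt Q$.
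\end{lemma}

\begin{proof}
Subdivide $G$ into unit edges. Every face becomes a polygon with an even number of sides. In each face, join the midpoints of opposite sides by arcs in general position, any two crossing once. These arcs form a curve system $C_0$. Two corners of a face at distance $j$ along its boundary are separated by exactly $j$ arcs. So the distance between two vertices of $\wt G$ is the least number of intersections with $\wt C_0$ of a path joining them. In particular, $\lim_n\crs(C_0,\gamma^n)/n$ is the stable translation length of $\gamma$ in $\wt G$, and $\crs(C_0,\gamma)>0$ for $\gamma\neq1$.

Apply the following two operations for as long as possible. The first is an opening that preserves $\crs$. The second is the deletion of a nonempty part of the system enclosed by a disk whose boundary misses the system; this also preserves $\crs$. The process ends with a system $C$. A simple closed curve disjoint from $C$ bounds a disk in $\Sigma$, and this disk misses $C$. So $C$ is cellular, and it is taut by Theorem \ref{thm:schrijver}.

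All openings can be made away from $G$, so each unit edge of $G$ meets $C$ at most once. Sending a vertex of $\wt G$ to the region of $\wt\Sigma\setminus\wt C$ containing it is therefore $1$-Lipschitz. The stable translation lengths in $\wt Q$ and $\wt G$ agree, so $h(Q)=h(G)$ by \cite{CK}.
\end{proof}

\begin{lemma}\label{lemma:long}
Let $G\subset\Sigma$ be a finite connected metric graph, and let $s$ exceed the growth rate of a component of $\wt G$. Then $G$ is a subgraph of a cellular metric graph $G'$ with $h(G')\leqslant s$.
\end{lemma}

\begin{proof}
Add edges with endpoints on $G$ until the graph is cellular, and give them length $R$. Let $N$ be the largest valence. There is a constant $P$ such that $\sum_ye^{-sd(x,y)}\leqslant P$ for every vertex $x$, where the sum and the distance are taken in the component of $\wt G$ containing $x$. A path in $\wt G'$ alternates between paths in $\wt G$ and new edges. So the corresponding sum in $\wt G'$ is at most $P\sum_{j\geqslant0}(NPe^{-sR})^j$, which is finite for large $R$.
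\end{proof}

\begin{lemma}\label{lemma:riem}
For every cellular metric graph $G\subset\Sigma$ with smooth edges and every $\eps>0$, some Riemannian metric $g$ induces the given lengths on $G$ and satisfies $h(g)\leqslant(1+\eps)h(G)$.
\end{lemma}

\begin{proof}
Choose a metric $g_*$ inducing the given lengths, and a smooth function $\psi\geqslant0$ vanishing exactly on $G$. Let $d_j$ be the distance on $\wt\Sigma$ for $g_j=(1+j\psi)g_*$, and let $d_G$ be the path metric of $\wt G$. Paths of bounded $g_j$-length between two points of $\wt G$ subconverge to paths in $\wt G$. Hence $d_j$ increases to $d_G$ on $\wt G\times\wt G$, uniformly on compact sets by Dini's theorem.

Let $D$ be the largest perimeter of a face. On a $g_j$-minimizing path between points of $\wt G$, each passage through a face has length at most $D$. So the path can be cut at points of $\wt G$ into pieces of length at most $1+D$, all but one of length at least $1$. The pairs of endpoints of these pieces lie in a fixed compact set modulo $\Gamma$. Thus $d_G\leqslant(1+\eps)d_j+\eps$ for large $j$, and we take $g=g_j$.
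\end{proof}

\subsection{Curves with many self-intersections}

\begin{lemma}\label{lemma:example}
For every $\Sigma$ and $k\geqslant1$, there are a Riemannian metric $g$ and a primitive class $\gamma$ with self-intersection number $k$ such that $h(g)\ell_g(\gamma)<\log(4k+1)+1$.
\end{lemma}

\begin{proof}
Take an essential pair of pants in $\Sigma$ and a spine made of two loops $a,b$, oriented so that the boundary curves are $a$, $b$ and $ab^{-1}$. The curve $\gamma=ab^k$ is the corkscrew of \cite{Bas,BPV}; it is primitive with self-intersection number $k$. Give the loops the lengths $\ell_a=\log(4k+1)$ and $\ell_b=\log(1+\frac1k)$. The Poincar\'e series of the resulting tree converges at $s$ exactly when
$$\frac2{e^{s\ell_a}-1}\cdot\frac2{e^{s\ell_b}-1}<1,$$
that is, when $s>1$. Since $\ell_a+k\ell_b<\log(4k+1)+1$, the result follows from Lemmas \ref{lemma:long} and \ref{lemma:riem}.
\end{proof}

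The next two lemmas show that this example is asymptotically optimal. A \emph{collar} is the standard annular neighborhood of a simple closed geodesic of length at most $2\sinh^{-1}(1)$. We recall the following facts, with universal constants; see \cite[Chapter 4]{Bu}. The collars are disjoint, and the injectivity radius is at least $\sinh^{-1}(1)$ outside them. A point $p$ in a collar is at distance at least $\log(1/\inj(p))-O(1)$ from its boundary. At most $O(1+1/\inj(p))$ deck transformations move a given lift of a point $p$ by at most $2$.

\begin{lemma}\label{lemma:spiral}
Fix $c>0$. Let $\gamma$ be a primitive closed geodesic on a closed orientable hyperbolic surface, with at least $k$ self-intersections and length at most $2\log k+c$. If $k$ is large, then $\gamma$ contains a loop that lies in a collar and winds around it $n\geqslant k-O(k^{2/3}\log^2k)$ times. The constants depend only on $c$.
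\end{lemma}

\begin{proof}
Put $r=k^{-2/3}$, and cut $\gamma$ into $O(\log k)$ arcs of length at most $1$. Suppose that two of these arcs, possibly equal, cross at a point $p$ with $\inj(p)\geqslant r$. Their crossings correspond to distinct deck transformations moving a lift of $p$ by at most $2$, so there are $O(1/r)$ of them. Hence only $O(k^{2/3}\log^2k)$ self-intersections occur where $\inj\geqslant r$.

A passage of $\gamma$ through a collar that reaches $\{\inj<r\}$ has length at least $\frac43\log k-O(1)$. This exceeds half the length of $\gamma$, so there is at most one such passage $\eta$. It accounts for all the remaining self-intersections. Let $\hat\eta$ be a lift of $\eta$, and let $b$ generate the stabilizer of the lifted collar. Each self-intersection of $\eta$ corresponds to a point of $\hat\eta\cap b^j\hat\eta$ with $j\geqslant1$, and each $j$ occurs at most once. The largest $j$ gives the required loop.
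\end{proof}

\begin{lemma}\label{lemma:entropy_spiral}
Let $\mu$ be the multicurve of a taut system. Suppose that, for some hyperbolic metric, a nonsimple primitive closed geodesic $\gamma$ contains a loop $\sigma$ that lies in a collar and winds around it $n\geqslant2$ times. Then $h(\mu)\,i(\mu,\gamma)\geqslant\log(4(n-1))+1$.
\end{lemma}

\begin{proof}
Scale $\mu$ so that $h(\mu)=1$, and measure lengths $|\cdot|$ with $d_\mu$. Let $p$ be the base point of $\sigma$. In $\pi_1(\Sigma,p)$ write $\sigma=b^n$, where $b$ generates the group of the collar, and let $a$ be the remaining loop of $\gamma$. Then $|a|+|\sigma|=i(\mu,\gamma)$. Since $\gamma$ is not a power of $b$, the elements $a$ and $b$ do not commute. So they freely generate a free subgroup of $\Gamma$.

The angular coordinate of the collar is strictly monotone along $\sigma$. Removing simple loops one at a time therefore decomposes $\sigma$ into $n$ loops, each winding once. Let $t>0$ be the least of their lengths. Order them so that the first contains $p$ and each of the others meets an earlier one. For $j\leqslant n$, splice together the first $j$ loops. For $j>n$, insert $j-n$ extra turns of the shortest loop into $\sigma$. In both cases we get a loop at $p$ representing $b^j$, of length at most $|\sigma|+(j-n)t$.

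The words $a^{\pm1}b^{j_1}a^{\pm1}b^{j_2}\cdots a^{\pm1}b^{j_m}$ with all $j_i\neq0$ are distinct. By \eqref{eqn:entropies}, the Poincar\'e series of $d_\mu$ converges for $s>1$. Hence $4\sum_{j\geqslant1}\exp\bigl(-s(i(\mu,\gamma)+(j-n)t)\bigr)<1$ for $s>1$. Letting $s\downarrow1$ gives
$$e^{i(\mu,\gamma)}\geqslant\frac{4e^{nt}}{e^t-1}\geqslant\frac{4n^n}{(n-1)^{n-1}}\geqslant4e(n-1),$$
as required.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $r>0$ less than half the injectivity radius of $g$. Take finite sets $P_1\subset P_2\subset\cdots\subset\Sigma$ such that $P_j$ is $\eta_j$-dense, where $\eta_j\leqslant r/4$ and $\eta_j\to0$. Let $G_j$ be the union of all geodesic segments of length at most $r$ between points of $P_j$. It is a finite graph.

If $p,p'\in\wt P_j$ and $d(p,p')>r$, cut a minimizing geodesic between them into pieces of length between $r/4$ and $r/2$, and move the division points to $\wt P_j$. This shows that
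$$d_{G_j}(p,p')\leqslant(1+8\eta_j/r)\,d(p,p')\qquad\text{for all }p,p'\in\wt P_j .$$
In particular $\wt G_j$ is connected, so $G_j$ is cellular. Since $d_{G_j}\geqslant d$, we have $h(G_j)\leqslant h(g)$.

Increase the edge lengths to rational numbers, by factors at most $1+\eta_j$. This does not increase the entropy. After rescaling, Lemma \ref{lemma:taut} and Theorem \ref{thm:square} apply. They give a Fuchsian representation $\rho_j$ and a $\rho_j$-equivariant map $F_j:\wt P_j\to\bbh^2$ whose Lipschitz constant for $d$ is at most $2h(g)(1+\eta_j)(1+8\eta_j/r)$.

Conjugate so that $F_j(p_0)=o$ for a fixed $p_0\in\wt P_1$. Along a subsequence, $\rho_j$ converges to a Fuchsian representation $\rho$, and $F_j$ converges pointwise on the dense set $\bigcup_j\wt P_j$. The limit extends to a $\rho$-equivariant $2h(g)$-Lipschitz map $\wt\Sigma\to\bbh^2$. This descends to a homotopy equivalence $\Sigma\to\bbh^2/\rho(\Gamma)$, which is homotopic to a diffeomorphism. Pulling back the hyperbolic metric by this diffeomorphism gives $g_0$.

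Finally, suppose that \eqref{eqn:main} holds on $\Sigma$ with a constant $c$ in place of $2$. Lemma \ref{lemma:example} gives $M_k\leqslant c\,(\log(4k+1)+1)$ for all $k$. By \eqref{eqn:SW}, $c\geqslant2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:currents}]
A filling multicurve with integer weights is represented by a taut system: take parallel copies of its geodesics and perturb them into general position. For such a multicurve the result follows from Theorem \ref{thm:square} and \eqref{eqn:entropies}, by comparing stable translation lengths. By scaling it holds for rational weights.

In general we use three facts from \cite{Bon}: weighted multicurves are dense among currents, $i$ is continuous, and the space of projective currents is compact. Choose rational multicurves $\mu_j\to\mu$. Then $i(\mu_j,\cdot)/i(\mu,\cdot)\to1$ uniformly on nonzero currents. So $\mu_j$ is filling for large $j$, and $h(\mu_j)\to h(\mu)$. Every closed curve has bounded length in the hyperbolic metrics obtained for the $\mu_j$. These metrics therefore subconverge in Teichm\"uller space, and the limit is the required $g_0$.
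\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ek}]
The upper bound is Lemma \ref{lemma:example}. For the lower bounds, let $\gamma$ be a curve on a surface $(Y,g)$ as in the definition of $E_k$, and let $E>h(g)\ell(\gamma)$. We may assume that $\gamma$ is a generic immersion. Its image is a finite metric graph $G$.

Let $Y_0$ be a regular neighborhood of $G$, together with the disks of $Y$ bounded by its boundary circles. Then $Y_0$ is $\pi_1$-injective in $Y$. In $Y_0$ the class of $\gamma$ is primitive and has self-intersection number at least $k$, so $\chi(Y_0)<0$. Glue a one-holed torus to each boundary circle of $Y_0$ to get a closed surface $\Sigma$. For any hyperbolic metric on $\Sigma$, the subsurface $Y_0$ is isotopic to one with geodesic boundary, and this one contains the geodesic of $\gamma$. So that geodesic is primitive and has at least $k$ self-intersections.

A component of the preimage of $G$ in $\wt\Sigma$ is isometric to one in $\wt Y$, so its growth rate is at most $h(g)$. Apply Lemma \ref{lemma:long} with $s$ close to $h(g)$, round the lengths up to nearby rational numbers, rescale, and apply Lemma \ref{lemma:taut}. We obtain a taut system on $\Sigma$ whose multicurve $\mu$ satisfies $h(\mu)\,i(\mu,\gamma)<E$. By Theorem \ref{thm:currents}, some hyperbolic metric $g_0$ satisfies
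$$M_k\leqslant\ell_{g_0}(\gamma)\leqslant2h(\mu)\,i(\mu,\gamma)<2E .$$
This proves that $E_k\geqslant\frac12M_k$.

To find the limit, it suffices by the upper bound to consider $E\leqslant\log(4k+1)+1$. Then $\ell_{g_0}(\gamma)\leqslant2\log k+O(1)$. Lemmas \ref{lemma:spiral} and \ref{lemma:entropy_spiral} give
$$E>\log\bigl(4k-O(k^{2/3}\log^2k)\bigr)+1=\log(4k)+1-o(1),$$
with universal constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hitchin}]
By \cite{MZ}, there is a geodesic current $\mu$ with $i(\mu,\gamma)=\log\frac{\lambda_1}{\lambda_n}(\rho(\gamma))$ for all $\gamma$. Since $\rho$ is Anosov \cite{La}, this function is at least a positive multiple of a hyperbolic length function. Hence $\mu$ is filling. Potrie and Sambarino \cite{PS} proved that its entropy is at most $\frac1{n-1}$. Now apply Theorem \ref{thm:currents}.
\end{proof}

\end{document}
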